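\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\de}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title[Singular times in the parabolic Signorini problem]{Free boundary regularity at almost every time for the parabolic Signorini problem in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the parabolic Signorini problem in $\R^{n+1}$ for solutions that increase in time, also known as the thin Stefan problem. The free boundary is known to be regular at almost every time when $n+1\le 4$. In higher dimensions, it was not known whether degenerate points can be present at all times.

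We prove that, in \emph{every} dimension and for \emph{every} such solution with a $C^\infty$ obstacle, the times at which the free boundary has a degenerate point form a set of Hausdorff dimension zero, and even of packing dimension zero. This is also new in $\R^3$, where the best known bound was $\frac12$.

Finally, we show that the result is sharp: after a rescaling, any compact set of Minkowski dimension zero is contained in the set of singular times of some solution.
\end{abstract}

\maketitle

\section{Introduction}

The parabolic Signorini problem describes diffusion through a semi-permeable membrane \cite{DL76}, as well as the melting of a thin sheet of ice on water \cite{CCT26}. Its free boundary develops singularities, for instance whenever the contact set changes topology.

The aim of this paper is to determine how often this can happen. The question was first addressed by Fern\'andez-Real and Ros-Oton \cite{FR21}, who showed that the non-regular part of the free boundary is lower dimensional at almost every time. We show that it is \emph{empty} outside a zero-dimensional set of times.

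\subsection{The parabolic Signorini problem}

Write $x=(x',y)\in\R^n\times\R$, $B_1^+=B_1\cap\{y>0\}$ and $B_1'=B_1\cap\{y=0\}$. Given an obstacle $\varphi=\varphi(x')$, we consider weak solutions of
\begin{equation}\label{eq.pb}
\left\{\begin{array}{rcll}
\de_tu-\Delta u&=&0&\textrm{ in } B_1^+\times(-1,0]\\
\min\{-\de_yu,\,u-\varphi\}&=&0&\textrm{ on } B_1'\times(-1,0].
\end{array}\right.
\end{equation}
As in \cite{FR21,CCT26}, we assume
\begin{equation}\label{eq.mon}
\de_tu>0\quad\textrm{in}\quad B_1^+\times(-1,0].
\end{equation}
This condition is natural in both models above. It cannot be removed, since a stationary solution may have the same degenerate points at all times.

\subsection{The free boundary}

The free boundary $\Gamma(u)$ is the relative boundary, in $B_1'\times(-1,0]$, of the contact set $\Lambda(u)=\{y=0,\ u=\varphi\}$. By the work of Danielli, Garofalo, Petrosyan and To \cite{DGPT17},
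\[
\Gamma(u)={\rm Reg}(u)\cup{\rm Deg}(u).
\]
Blow-ups have homogeneity $\frac32$ at \emph{regular} points, and at least $2$ at \emph{degenerate} points. Near a regular point the free boundary is $C^{1,\alpha}$ \cite{DGPT17,PZ19}, and it is $C^\infty$ if $\varphi$ is analytic \cite{BSZ17}. We denote the set of \emph{singular times} by
\[
\mathcal S(u):=\{t\in(-1,0]: (x,t)\in{\rm Deg}(u)\textrm{ for some }x\}.
\]

For $C^\infty$ obstacles, and under \eqref{eq.mon}, the following is known.
\begin{itemize}
\item For a.e.\ $t_\circ$, the set ${\rm Deg}(u)\cap\{t=t_\circ\}$ has dimension at most $n-1-\alpha_\circ$, for some $\alpha_\circ>0$ \cite[Theorem 1.4]{FR21}.
\item Carducci, Colombo and Torres-Latorre \cite{CCT26} recently proved that $\mathcal S(u)$ has measure zero if $n+1\le4$. They also proved that its Hausdorff dimension is zero if $n+1=2$, and at most $\frac12$ if $n+1=3$. For $n+1\ge5$ they lowered the bound of \cite{FR21} to $n-3$.
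\item Degenerate points have homogeneity $2$ or $3$, and those of homogeneity $3$ occur in a null set of times in any dimension \cite{CCT26}.
\end{itemize}
These results follow the strategy of Figalli, Ros-Oton and Serra \cite{FRS20,FRS24}; see \cite{FRS24,Col25} for the classical Stefan problem, and \cite{FR21,FT23} for the elliptic Signorini problem. In that strategy one bounds the dimension of the spatial projection of the degenerate set, and then the rate at which the free boundary moves away from each of its points. At points of homogeneity $2$ these two numbers are $n-1$ and $2$. This gives the bound $\frac{n-1}{2}$ for the set of times, which says nothing when $n\ge4$.

\subsection{Our results}

The main theorem removes the restriction on the dimension.

\begin{thm}\label{thm.main}
Let $n\ge1$, $\varphi\in C^\infty(B_1')$, and let $u$ be any solution of \eqref{eq.pb} satisfying \eqref{eq.mon}. Then
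\[
\dim_{\mathcal H}\mathcal S(u)=\dim_{\mathcal P}\mathcal S(u)=0 .
\]
In particular, for all $t_\circ$ outside a set of dimension zero, the whole free boundary $\Gamma(u)\cap\{t=t_\circ\}$ is an $(n-1)$-dimensional manifold of class $C^{1,\alpha}$, and of class $C^\infty$ if $\varphi$ is analytic.
\end{thm}

Here $\dim_{\mathcal P}$ is the packing dimension. Thus, for every $\eps>0$, the set $\mathcal S(u)$ is a countable union of sets of upper Minkowski dimension at most $\eps$; see \cite[Chapter 5]{Mat95}. No perturbation of the obstacle or of the boundary data is involved.

\begin{rem}
By \cite[Theorem 1.1]{CCT26}, the free boundary is locally the graph $t=\tau(x')$ of a $C^1$ function whose critical points are the degenerate points. So Theorem~\ref{thm.main} says that $\tau$ satisfies the Morse--Sard theorem in the form that holds for $C^\infty$ functions, although no such regularity is available for $\tau$.
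\end{rem}

Let us describe the proof. At a degenerate point $P$ of homogeneity $2$, the second blow-up is again of homogeneity $2$ \cite{CCT26}, so there is no higher order polynomial expansion of $u$. We use polynomials in a different way. We regard the translates $u(a+\cdot)$, for $a$ near $P$, as a family of solutions, and we approximate them by polynomials in the \emph{parameter}~$a$. There are three steps.

First, we show that in the region $\{|x|\le|t|^{9/20},\ t<0\}$ preceding $P$, the solution is regular at a scale only slightly smaller than $|t|^{1/2}$. This region is much wider than a paraboloid, so whatever happens outside has an exponentially small effect near its axis.

Second, we show that polynomial dependence on $a$ passes from one scale to a much smaller one, with an error below any prescribed power, as long as $u(a+\cdot)$ stays close to $u(P+\cdot)$.

Third, we iterate. The parameters for which the two solutions stay close are described by a semialgebraic set of bounded complexity. By \eqref{eq.mon}, time is almost constant on each connected component of this set.

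The use of semialgebraic sets to count critical values is due to Yomdin \cite{Yom83,YC04}, who applied it to Taylor polynomials of smooth functions. From \cite{CCT26} we use the description of the first blow-ups, recalled in Proposition~\ref{prop.deg}.

\subsection{Examples with many singular times}

Our second result shows that Theorem~\ref{thm.main} is essentially optimal.

\begin{thm}\label{thm.ex}
Let $n\ge1$, and let $\mathcal T\subset\R$ be a compact set of Minkowski dimension zero. For every small $\eps>0$, there exist $\varphi\in C^\infty(\R^n)$ and a solution $u$ of \eqref{eq.pb}--\eqref{eq.mon} such that
\[
-\tfrac12+\eps\mathcal T\subset\mathcal S(u).
\]
\end{thm}

In particular, $\mathcal S(u)$ can be uncountable, already in the plane. We do not know whether this can happen for analytic obstacles.

\subsection{Organization of the paper}

Section~\ref{sec.stable} fixes the setting and collects the known results that we use. Sections~\ref{sec.quad}, \ref{sec.poly} and \ref{sec.main} carry out the three steps above. Theorem~\ref{thm.ex} is proved in Section~\ref{sec.ex}.

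\section{Degenerate points and stable points}\label{sec.stable}

We write $X=(x,t)$, $\rho X=(\rho x,\rho^2t)$, $|X|=\max\{|x|,|t|^{1/2}\}$ and $H=\de_t-\Delta$. A point is \emph{thin} if $y=0$, and vectors of $\R^n=\R^n\times\{0\}$ are \emph{tangential}. We set
\[
Q_r=B_r\times(-r^2,0],\qquad \C_r=B_r\times(-r^2,r^2),\qquad \|w\|_r=\|w\|_{L^\infty(Q_r)} ,
\]
and $Q_r(X)=X+Q_r$, $\C_r(X)=X+\C_r$. The notation $O(r^\infty)$ means $O(r^N)$ for every $N$.

Theorem~\ref{thm.main} is local, and we may ignore the final time. By Borel's lemma there is a smooth function $\Phi(x)$, even in $y$, whose Taylor series in $y$ is $\sum_k(-1)^ky^{2k}\Delta^k\varphi/(2k)!$. Until the end of Section~\ref{sec.main}, we replace $u$ by the even extension of $u-\Phi$. Then
\begin{equation}\label{eq.zero}
Hu\ge f,\qquad u\ge0\ \textrm{ on }\{y=0\},\qquad Hu=f\ \textrm{ outside }\Lambda(u)=\{y=0,\ u=0\},
\end{equation}
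where $f=\Delta\Phi$ is smooth and vanishes to infinite order on $\{y=0\}$. The function
\[
\theta:=\de_tu
\]
is unchanged. An even solution of \eqref{eq.zero} with $f=0$ will be called an \emph{exact solution}; it need not be monotone in time.

Solutions are locally Lipschitz in $(x,t)$, and of class $H^{3/2,3/4}$ on each side of $\{y=0\}$, with interior estimates \cite{DGPT17,PZ19}. Two solutions with right-hand sides $f_1,f_2$ satisfy
\begin{equation}\label{eq.kato}
H|u_1-u_2|\le|f_1-f_2| .
\end{equation}
Let $Zu:=x\cdot\nabla u+2t\theta-2u$. We can apply \eqref{eq.kato} to $u$ and $0$, or to $u$ and its translations or dilations. Hence, if $w$ is $u$, or $\theta$, or a tangential derivative $\de_eu$, or $Zu-2t_\circ\theta$ with $t_\circ\in\R$, then
\begin{equation}\label{eq.jac}
Hw=g\ \textrm{ outside }\Lambda(u),\qquad H|w|\le|g|,
\end{equation}
where $g$ vanishes to infinite order on $\{y=0\}$. In particular $\nabla\de_eu\in L^2_{\rm loc}$.

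We use two standard estimates for functions with $H|w|\le|g|$. The first is
\begin{equation}\label{eq.mean}
\|w\|_1\le C\|w\|_{L^1(Q_2)}+C\|g\|_2 .
\end{equation}
The second follows by comparison with the heat kernel: for $r\le R/10$,
\begin{equation}\label{eq.fwd}
\sup_{\C_{2r}}|w|\le \frac{C}{r^{n+3}}\int_{-6r^2}^{-5r^2}\!\!\int_{B_R}|w|\,e^{-\frac{|x|^2}{100r^2}}+Ce^{-R/r}\sup_{\C_R}|w|+Cr^2\sup_{\C_R}|g| .
\end{equation}
Taking $R=r^{1/2}$, we get that for $w$ as in \eqref{eq.jac} and $X$ thin,
\begin{equation}\label{eq.two}
\|w(X+\cdot)\|_{Lr}\le AL^3\ \textrm{ for }1\le L\le r^{-1/2}\quad\Longrightarrow\quad\sup_{\C_{2r}(X)}|w|\le CA+O(r^\infty).
\end{equation}

Let $\mathcal P$ be the set of nonzero $2$-homogeneous harmonic polynomials $p=p(x)$ that are even in $y$ and nonnegative on $\{y=0\}$.

\begin{prop}[\cite{DGPT17,CCT26}]\label{prop.deg}
At each $P\in{\rm Deg}(u)$, one of the following holds as $X\to0$ with $t\le0$.
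\begin{enumerate}
\item[(i)] {\rm(Quadratic points)} $u(P+X)=p(x)+o(|X|^2)$, for some $p\in\mathcal P$.
\item[(ii)] {\rm(Cubic points)} $u(P+X)=q_P(X)+O(|X|^{3+\alpha})$ for some $\alpha\in(0,1]$, where
\[
q_P=-|y|\,(Bx'\cdot x'-k_\circ t)+k_1|y|^3,\qquad k_\circ>0,\quad B\ge0 .
\]
\end{enumerate}
\end{prop}

See \cite[Section 1.3]{CCT26}; the correction of the obstacle used there agrees with ours to high order. In (ii), the blow-up is stated there to be the even reflection of a cubic polynomial vanishing on $\{y=0\}$. Since it solves the Signorini problem for $t\le 0$, it has the form above with $B\ge0$. Moreover $k_\circ>0$, because $\theta\ge c|y|$ near $P$ by Hopf's lemma.

\begin{defi}
The \emph{models} are the functions $1$, $-|y|$, and ${\rm Re}(x'\cdot e+i|y|)^{3/2}$ with $e\in\mathbb S^{n-1}$. A thin point $X$ is \emph{$\eta$-stable} for a function $U$, at \emph{scale} $\ell$ and with \emph{amplitude} $A>0$, if for some model $W_\circ$
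\[
|A^{-1}U(X+\ell\,\cdot)-W_\circ|\le\eta\quad\textrm{in}\quad\C_1 .
\]
\end{defi}

We need the theory of regular points in the following quantitative form.

\begin{prop}[\cite{DGPT17,PZ19,BSZ17}]\label{prop.reg}
There are $\eta_\circ,c>0$ depending only on $n$, and $C_k$ depending only on $n$ and $k$, with the following property. Let $W$ be an exact solution with $|W-W_\circ|\le2\eta_\circ$ in $\C_1$.

If $W_\circ=1$, then $\Lambda(W)$ is empty. If $W_\circ=-|y|$, then $\Lambda(W)$ contains all thin points of $\C_{1/2}$. If $W_\circ={\rm Re}(x_n+i|y|)^{3/2}$, then on $\C_{1/2}\cap\{y=0\}$ we have
\[
\Lambda(W)=\{x_n\le \gamma(x_1,\dots,x_{n-1},t)\},\qquad W\ge c\,(x_n-\gamma)_+^{3/2},
\]
with $\|\gamma\|_{C^1}\le\frac1{100}$ and $\|\gamma\|_{C^k}\le C_k$. Moreover, if $(x,t)\in\Gamma(W)\cap\C_{1/2}$, and $\nu$ is a tangential unit vector with $\nu\cdot e_n\ge\frac12$, then
\begin{equation}\label{eq.exp}
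\Big|\de_\nu W(x+s\nu,t)-s^{1/2}\sum_{j<k}b_js^j\Big|\le C_ks^{k+1/2}\quad\textrm{for}\quad0<s<\tfrac14,
\end{equation}
with $|b_j|\le C_k$ and $b_0\ge c$.
\end{prop}

\begin{proof}
We explain why the constants in the cited works are uniform. By the interior estimates, $\nabla W$ is close to $\nabla W_\circ$, which settles the first two cases. In the third, $|\de_tW|$ is bounded, subcaloric, and small away from $\{y=0\}$. It is therefore small by \eqref{eq.mean}. Then \cite[Lemma 11.5]{DGPT17} shows that $W$ is monotone in a wide cone of directions around $e_n$ in the $(x',t)$ variables. So $\Gamma(W)$ is a graph with small Lipschitz norm, and $|\de_tW|\le\de_nW$.

The boundary Harnack inequality of \cite{PS14} and its higher order version in \cite{BSZ17} now bound $\gamma$ in $C^{1,\alpha}$ and in every $C^k$. Their constants depend on $W$ only through the size of $\de_nW$ at interior points, where it is close to $\de_nW_\circ$. The expansion \eqref{eq.exp} is the Schauder estimate in slit domains of \cite[Section 2]{BSZ17}, applied to $\de_\nu W$. Comparing it with $\de_\nu W_\circ$ at a small fixed $s$ gives $b_0\ge c$. The lower bound for $W$ follows by integration, since $\de_nW\ge0$.
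\end{proof}

\begin{lem}\label{lem.global}
Let $W$ be an exact solution in $\R^{n+1}\times\R$ with $\de_tW\ge0$ and $|W|\le C(1+|X|)^{5/2}$. Assume that $W$ does not coincide in $\{t\le0\}$ with an element of $\mathcal P\cup\{0\}$. Then, for every $\eta>0$, the origin is $\eta$-stable for $W$ at some scale $\ell\le\frac12$.
\end{lem}

\begin{proof}
If $W(0)>0$ we use the model $1$. If $W(0)=0$ and $\de_yW(0^+)<0$ we use the model $-|y|$. Otherwise, $W=O(|X|^{3/2})$ at the origin.

The Almgren--Poon frequency of $W$ is nondecreasing, and its limits at $0$ and $\infty$ are homogeneities of nontrivial homogeneous solutions \cite{DGPT17}. Here both limits lie in $[\frac32,\frac52]$. There are no homogeneities in $(\frac32,2)$ by \cite{DGPT17}, nor in $(2,3)$ by \cite[Theorem 3.1]{Col25}.

If the limit at $0$ is $2$, the frequency is constant. Then $W$ is, for $t\le0$, a $2$-homogeneous caloric polynomial \cite[Chapter 12]{DGPT17}. Since $W(0,t)\ge0$ for $t<0$ and $\de_tW\ge0$, it does not depend on $t$. So it belongs to $\mathcal P$, which is excluded.

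Hence the limit at $0$ is $\frac32$. A sequence of normalized rescalings converges in $\{t\le0\}$ to ${\rm Re}(x'\cdot e+i|y|)^{3/2}$, with uniform polynomial growth. By \eqref{eq.fwd} and \eqref{eq.kato}, the convergence holds in $\C_1$ as well.
\end{proof}

\section{Behaviour of the solution before a quadratic point}\label{sec.quad}

The goal of this section is Proposition~\ref{prop.horn}. We start with a linear estimate, in the spirit of the three-annulus lemma of Simon \cite{Sim83}.

\begin{lem}\label{lem.three}
Let $\mu>0$ not be an integer. There are $\eta,C>0$, depending only on $n$ and $\mu$, such that the following holds. Let $0<\ell<R$, and let $w\in L^\infty(Q_R)$ satisfy $H|w|\le|g|$. Assume that for each $\rho\in[\ell,R]$ there are two subspaces of $\R^{n+1}$ of codimension $2$, such that $Hw=g$ at the points $(x,t)\in Q_\rho$ with $x$ at distance more than $\eta\rho$ from both. Then, for all $\rho\in[\ell,R]$,
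\[
\rho^{-\mu}\|w\|_\rho\le C\Big(\ell^{-\mu}\|w\|_\ell+R^{-\mu}\|w\|_R+\sup_{\ell\le\sigma\le R}\sigma^{2-\mu}\|g\|_\sigma\Big).
\]
\end{lem}

\begin{proof}
Suppose that $w_k$ is a counterexample with $\eta=1/k$ and $C=k$. Choose $\rho_k\in[\ell_k,R_k]$ where $\rho^{-\mu}\|w_k\|_\rho$ is at least half of its supremum, and set $v_k=w_k(\rho_k\cdot)/\|w_k\|_{\rho_k}$. Then $R_k/\rho_k\to\infty$, the rescaled right-hand sides tend to zero, and
\[
\|v_k\|_{\ell_k/\rho_k}\to0,\qquad\|v_k\|_L\le2L^\mu\quad\textrm{for}\quad \ell_k/\rho_k\le L\le R_k/\rho_k .
\]
In each $Q_L$, a subsequence converges locally uniformly, outside two subspaces of codimension $2$, to a bounded caloric function. Such subspaces have zero capacity, so they are removable. We obtain a caloric function $v$ in $\{t\le0\}$ with $\|v\|_L\le2L^\mu$ for all $L>0$. Since $\mu\notin\N$, Liouville's theorem gives $v=0$. By dominated convergence and \eqref{eq.mean}, $\|v_k\|_1\to0$. This contradicts $\|v_k\|_1=1$.
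\end{proof}

We say that $u$ is \emph{$\eta$-quadratic} at a thin point $X$ and scale $\rho$ if
\[
\|u(X+\rho\,\cdot)-q\|_1\le\eta\|q\|_1\quad\textrm{for some}\quad q\in\mathcal P .
\]
The form $q(x',0)$ has an eigenvalue comparable to $\|q\|_1$. So in this case $\Lambda(u(X+\cdot))\cap Q_\rho$ lies within distance $C\sqrt\eta\,\rho$ of a subspace of codimension $2$, as required in Lemma~\ref{lem.three}. Also, the ratio of the suprema of $|u|$ in $Q_\rho(X)$ and $Q_{\rho/2}(X)$ is $4+O(\eta)$. Hence, if $u$ is $\eta$-quadratic at $X$ at all scales in $[\rho,L\rho]$, then
\begin{equation}\label{eq.amp}
C^{-1}L^{2-C\eta}\le\frac{\|u(X+\cdot)\|_{L\rho}}{\|u(X+\cdot)\|_{\rho}}\le CL^{2+C\eta}.
\end{equation}

In the rest of the section the origin is a quadratic point, with blow-up $p$, and
\[
K:=\{y=0,\ p=0\}.
\]
This subspace has codimension at least $2$ in $\R^{n+1}$. Constants, and the small radius $r_\circ$, may depend on $u$ and on the point.

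We say that $v_k\to v$ \emph{off $K$} if the $v_k$ are locally uniformly bounded in $\{t\le0\}$, and converge locally uniformly outside $K\times\R$. The sequences below satisfy $Hv_k\to0$ smoothly away from $K$. So the convergence is smooth there, and $v$ is caloric across $K$.

Let $w$ be as in \eqref{eq.jac}, let $\mu\notin\N$, and set $\phi(\rho)=\rho^{-\mu}\|w\|_\rho$. Lemma~\ref{lem.three} gives
\begin{equation}\label{eq.phi}
\phi(\rho)\le C\phi(\ell)+C\quad\textrm{for}\quad 0<\ell\le\rho\le r_\circ .
\end{equation}
Therefore, \emph{if $\phi$ is unbounded}, then after decreasing $r_\circ$,
\begin{equation}\label{eq.doub}
\lim_{\rho\to0}\rho^{-\mu}\|w\|_\rho=\infty,\qquad \|w\|_{L\rho}\le CL^\mu\|w\|_\rho\quad\textrm{for}\quad\rho\le L\rho\le r_\circ .
\end{equation}
We apply this first to $\theta$. The arguments for (i) and (iii) below are adapted from \cite{FRS24}.

\begin{lem}\label{lem.theta}
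Let $m(\rho):=\|\theta\|_\rho$. Then:
\begin{enumerate}
\item[(i)] $m(\rho)\ge c_\eps\rho^\eps$ for every $\eps>0$.
\item[(ii)] $m(L\rho)\le CL^{1/2}m(\rho)$ for $\rho\le L\rho\le r_\circ$. If $\rho_k\to0$, a subsequence of $\theta(\rho_k\cdot)/m(\rho_k)$ converges off $K$ to a positive constant.
\item[(iii)] Near the origin, $\de_{ee}u\ge-C\theta$ in $\{y\ne0\}$ for all tangential unit vectors $e$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\psi_L\ge0$ be the first Dirichlet eigenfunction of $-\Delta+\frac12z\cdot\nabla$ in $\Omega_L=\{z\in B_L:{\rm dist}(z,K)>1/L\}$, with eigenvalue $\eps_L$. Since $K$ has zero capacity, $\eps_L\to0$ as $L\to\infty$. For large $s$, the nonnegative function $\Theta(z,s)=\theta(e^{-s/2}z,-e^{-s})$ solves $\de_s\Theta=\Delta\Theta-\frac12z\cdot\nabla\Theta$ near $\overline{\Omega_L}$. Hence $I(s)=\int\Theta\,\psi_L\,e^{-|z|^2/4}\,dz>0$ satisfies $I'\ge-\eps_LI$. This gives $m(\rho)\ge c_L\rho^{2\eps_L}$.

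(ii) By (i), we can use \eqref{eq.doub} with $\mu=\frac12$. Any limit is constant by Liouville's theorem, and it is nonzero by \eqref{eq.mean}.

(iii) For $C_1\ge0$ and small $h>0$, let
\[
v=h^{-2}\Big(\tfrac12u(x+he,t+C_1h^2)+\tfrac12u(x-he,t+C_1h^2)-u(x,t)\Big).
\]
Then $v\ge0$ on $\Lambda(u)$, and $Hv\ge-C_2$ outside $\Lambda(u)$. When $C_1=0$, the function $v$ is bounded in $L^2_{\rm loc}$, so \eqref{eq.mean} applied to $v_-$ gives $v\ge-C_2$. As $\theta\ge0$, this bound holds for all $C_1$, with the same $C_2$.

Fix a small $r>0$ and $X_\circ\in Q_{r/2}$. In the cylinder $\{|x'-x_\circ'|<r,\ |y|<r,\ t_\circ-r^2<t\le t_\circ\}$ consider
\[
v+M\big(|x'-x'_\circ|^2+t_\circ-t-(n+1)y^2\big).
\]
It is nonnegative on $\Lambda(u)$. For $M$ large, it is supercaloric outside $\Lambda(u)$, and nonnegative on the part of the parabolic boundary where $(n+1)y^2\le r^2/2$. On the remaining part $\theta\ge c>0$, so it is nonnegative there if $C_1$ is large. The maximum principle gives $v(X_\circ)\ge0$, and we let $h\to0$.
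\end{proof}

The next lemma is closely related to the classification of second blow-ups in \cite{CCT26}. We give a direct proof.

\begin{lem}\label{lem.Z}
We have $\|Zu\|_\rho=o(\rho^2m(\rho))$ as $\rho\to0$.
\end{lem}

\begin{proof}
Let $\mathcal Q$ be the space of parabolically $2$-homogeneous caloric polynomials that are even in $y$. The function $E(\rho):=\rho^{-2}\min_{\Pi\in\mathcal Q}\|u-\Pi\|_\rho$ is bounded. Write $\langle L\rangle=\max\{L,1/L\}^{1/2}$.

\smallskip\noindent{\bf Step 1.} Suppose that $\rho_k\to0$, $F_k\ge m(\rho_k)$, and
\begin{equation}\label{eq.env}
E(L\rho_k)\le C\langle L\rangle F_k\quad\textrm{for}\quad0<L\le r_\circ/\rho_k .
\end{equation}
We claim that, along a subsequence, there are $\Pi_k\in\mathcal Q$ such that
\[
v_k:=\frac{(u-\Pi_k)(\rho_k\cdot)}{\rho_k^2F_k}\to0\quad\textrm{off }K .
\]
Indeed, take first the minimizer at scale $\rho_k$. The minimizers at scales $\rho$ and $2\rho$ differ by at most $C(E(\rho)+E(2\rho))$ in $Q_1$. Summing over dyadic scales, we get $\|v_k\|_L\le C\max\{L^{3/2},L^{5/2}\}$. So a subsequence converges off $K$ to an element of $\mathcal Q$, which we absorb into $\Pi_k$.

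\smallskip\noindent{\bf Step 2.} We show that $E\le Cm$. Otherwise $E(R_k)/m(R_k)\to\infty$ for some $R_k\to0$. Choose $\rho_k\in(0,r_\circ]$ where $E(\rho)/\langle\rho/R_k\rangle$ is at least half of its supremum. Then \eqref{eq.env} holds with $F_k=E(\rho_k)$. Since $m(\rho_k)\le C\langle\rho_k/R_k\rangle m(R_k)$, we have $m(\rho_k)=o(F_k)$. In particular $\rho_k\to0$.

Let $\Pi_k$ and $v_k$ be given by Step 1. At a fixed point with $y\neq0$, the derivatives $\de_tv_k$ and $D^2v_k$ tend to zero. By Lemma~\ref{lem.theta}(iii), it follows that
\[
|\de_t\Pi_k|=o(F_k),\qquad D^2_{x'}\Pi_k\ge-o(F_k).
\]
Hence $v_k\le\eps_k$ on the rescaled contact set in $Q_2$, for some positive $\eps_k\to0$. Then both $(v_k-\eps_k)_+$ and $(v_k)_-$ are subcaloric in $Q_2$, up to a right-hand side that tends to zero. By \eqref{eq.mean}, $\|v_k\|_1\to0$. But $\|v_k\|_1\ge E(\rho_k)/F_k=1$, a contradiction.

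\smallskip\noindent{\bf Step 3.} By Step 2 and Lemma~\ref{lem.theta}(ii), Step 1 applies to any $\rho_k\to0$, with $F_k=m(\rho_k)$. Since $Z\Pi_k=0$,
\[
\frac{(Zu)(\rho_k\cdot)}{\rho_k^2m(\rho_k)}=x\cdot\nabla v_k+2t\,\de_tv_k-2v_k .
\]
The right-hand side tends to zero outside $K\times\R$. It is also bounded in $L^2(Q_2)$. Indeed, $\nabla v_k$ is controlled by Caccioppoli's inequality for bounded supersolutions. The function $\de_tv_k$ differs from $\theta(\rho_k\cdot)/m(\rho_k)$ by a constant, and this constant is bounded because $\de_tv_k\to0$ at some point. So the right-hand side tends to zero in $L^1(Q_2)$, and we conclude by \eqref{eq.jac} and \eqref{eq.mean}.
\end{proof}

We now split the tangential directions. Let
\[
K_0:=\{e\in\R^n:\|\de_eu\|_\rho=O(\rho^{3/2})\textrm{ as }\rho\to0\},
\]
and let $K_1$ be its orthogonal complement in $\R^n$.

\begin{lem}\label{lem.K1}
Let $\rho_k\to0$, and let $e_k\in K_1$ be unit vectors. Then a subsequence of
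\[
v_k:=(\de_{e_k}u)(\rho_k\cdot)/\|\de_{e_k}u\|_{\rho_k}
\]
converges off $K$ to a linear function $b\cdot x'$, with $b\in K_1\setminus\{0\}$. Moreover, for every $\eps>0$ we have $\|\de_eu\|_\rho\ge c_\eps\rho^{1+\eps}$ for all unit $e\in K_1$ and small $\rho$.
\end{lem}

\begin{proof}
For each unit $e\in K_1$, \eqref{eq.doub} holds for $\de_eu$ with $\mu=\frac32$. It holds uniformly in $e$ by compactness: the constant in \eqref{eq.phi} does not depend on $e$, and a strict lower bound for $\phi$ at one scale is an open condition on $e$.

Next, $\|\nabla u\|_\ell\le C\ell$. So Lemma~\ref{lem.three}, with $\mu=\frac12$ and $\ell\to0$, gives $\|v_k\|_L\le CL^{1/2}$ for $L\le1$. Any limit $v$ is thus caloric, vanishes at the origin, and grows at most like $|X|^{3/2}$. It is even in $y$, and nonzero by \eqref{eq.mean}. Hence $v=b\cdot x'$ with $b\neq0$. For $z\in K_0$,
\[
\de_zv_k=\de_{e_k}\big[(\de_zu)(\rho_k\cdot)\big]/\|\de_{e_k}u\|_{\rho_k}\to0
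\]
in distributions, by the first part of \eqref{eq.doub}. So $b\in K_1$.

It follows that the ratio between the averages of $|\de_eu|$ over $Q_{2\rho}$ and over $Q_\rho$ tends to $2$, uniformly in $e$. Iterating gives the lower bound.
\end{proof}

\begin{prop}\label{prop.horn}
Let the origin be a quadratic point, and let $0<\eps<\frac1{20}$. If $r$ is small enough, every point
\[
X=(x',0,-r^2),\qquad|x'|\le r^{9/10},
\]
is $\eta_\circ$-stable for $u$, at a scale $\ell\in[r^{1+\eps},|X|/2]$ and with amplitude $A\ge r^{2+3\eps}$.
\end{prop}

\begin{proof}
Fix $\eta>0$ small, depending on $n$ and $\eps$.

\smallskip\noindent{\bf Step 1.} Let $X_k=(x_k',0,t_k)\to0$, with $x_k'\in K_1$ and $t_k<0$. Set $R_k=|X_k|$ and $\ell_k=R_k^{1+\eps/2}$. We claim that, for large $k$, the function $u$ fails to be $\eta$-quadratic at $X_k$ at some scale in $[\ell_k,R_k]$.

Suppose not, and pass to a subsequence with $R_k^{-1}X_k\to X_\infty=(x'_\infty,0,t_\infty)$. Then $|X_\infty|=1$. We consider two kinds of functions $w_k$, with normalizing factors $N_k$:
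\begin{align*}
w_k&=\de_{e_k}u,& N_k&=\|\de_{e_k}u\|_{R_k},\qquad e_k\in K_1,\ |e_k|=1;\\
w_k&=R_k^{-1}(Zu-2t_k\theta),& N_k&=R_k\,m(R_k).
\end{align*}
In both cases $N_k\ge R_k^{1+\eps/8}$ for large $k$, and $w_k(R_k\cdot)/N_k$ subconverges off $K$ to a caloric function $w_\infty$. This follows from Lemmas~\ref{lem.theta}--\ref{lem.K1}.

By \eqref{eq.amp} and the gradient estimate, $|u|+\ell_k|\nabla u|\le C\ell_k^{2-C\eta}$ in $Q_{\ell_k}(X_k)$. Since $\theta$ is bounded and $Zu-2t_k\theta=x\cdot\nabla u+2(t-t_k)\theta-2u$, in both cases
\[
|w_k|\le C\ell_k^{1-C\eta}\quad\textrm{in}\quad Q_{\ell_k}(X_k).
\]
We apply Lemma~\ref{lem.three} at $X_k$, with $\mu=\frac12$. For fixed $s\in(0,1)$ and large $k$, we obtain
\[
\sup_{Q_{sR_k}(X_k)}|w_k|\le Cs^{1/2}\big(R_k^{1/2}\ell_k^{1/2-C\eta}+N_k\big)\le Cs^{1/2}N_k ,
\]
because $R_k^{1/2}\ell_k^{1/2-C\eta}\le R_k^{1+\eps/8}$ when $\eta$ is small. Letting $k\to\infty$ and then $s\to0$, we find
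\[
w_\infty(X_\infty)=0 .
\]

In the second case, Lemmas~\ref{lem.theta} and \ref{lem.Z} give $w_\infty\equiv-2ct_\infty$ with $c>0$. So $t_\infty=0$. For the first case, choose an $L^2(Q_1)$-orthonormal basis of the space $\{(\de_eu)(R_k\cdot):e\in K_1\}$. By Lemma~\ref{lem.K1}, it subconverges to an orthonormal basis of $\{b\cdot x':b\in K_1\}$. All these linear functions vanish at $x'_\infty\in K_1$, so $x_\infty'=0$. This contradicts $|X_\infty|=1$.

\smallskip\noindent{\bf Step 2.} We show that if $x'\in K_1$, $t<0$, and $R=|X|$ is small, then $X=(x',0,t)$ is $\frac{\eta_\circ}2$-stable at a scale in $[R^{1+\eps},R/2]$, with amplitude at least $R^{2+3\eps}$. It is enough to prove this along a subsequence of any sequence $X_k$ as in Step 1, with $R_k^{-1}X_k\to X_\infty$.

By \eqref{eq.two}, the functions $R_k^{-2}u(R_k\cdot)$ are uniformly Lipschitz in $\C_2$. If $p(x_\infty)>0$, we can therefore use the model $1$, at a small fixed multiple of $R_k$.

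Otherwise $x_\infty\in K$, and $p$ is invariant in the direction $x_\infty$. Hence, for $r_\circ$ small and $k$ large, $u$ is $\eta$-quadratic at $X_k$ at all scales in $[R_k,r_\circ]$. Let $\rho_k$ be the infimum of those $\rho$ for which this holds in $[\rho,r_\circ]$. By Step 1, $R_k^{1+\eps/2}\le\rho_k\le R_k$. Set
\[
A_k=\|u(X_k+\cdot)\|_{\rho_k},\qquad W_k=A_k^{-1}u(X_k+\rho_k\cdot).
\]
By \eqref{eq.amp} and \eqref{eq.two}, we have $A_k\ge c\rho_k^{2+C\eta}$, and $|W_k|\le CL^{2+C\eta}$ in $\C_L$ for each $L\ge1$ and large $k$. So $W_k$ subconverges locally uniformly to an exact solution $W$ in $\R^{n+1}\times\R$, with $\de_tW\ge0$ and $\|W\|_1=1$.

If $W$ agreed with an element of $\mathcal P$ in $\{t\le0\}$, then $u$ would be $\eta$-quadratic at $X_k$ at all scales in $[\rho_k/2,2\rho_k]$. This contradicts the definition of $\rho_k$. So, by Lemma~\ref{lem.global}, the origin is $\frac{\eta_\circ}{4}$-stable for $W$, at some scale $\ell\le\frac12$ and with some amplitude $A$. For large $k$, the point $X_k$ is then $\frac{\eta_\circ}2$-stable for $u$ at scale $\ell\rho_k\ge R_k^{1+\eps}$, with amplitude $AA_k\ge R_k^{2+3\eps}$.

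\smallskip\noindent{\bf Step 3.} In general, write $x'=z+x_1'$ with $z\in K_0$ and $x_1'\in K_1$. Let $X_1=(x_1',0,-r^2)$, so that $r\le|X_1|\le|X|\le r^{9/10}$. By the definition of $K_0$ and \eqref{eq.two},
\[
|u(X+\cdot)-u(X_1+\cdot)|\le C|z|\,(r^{9/10})^{3/2}\le Cr^{9/4}\quad\textrm{in}\quad\C_{|X|}.
\]
This is $o(r^{2+3\eps})$, so the result follows from Step 2 applied to $X_1$.
\end{proof}

\section{Polynomial dependence under perturbations}\label{sec.poly}

Let $\A\subset\R^{n+1}$ be a nonempty bounded set of parameters, and let $a\mapsto F_a$ be a map from $\A$ to a normed space $\mathcal B$. We define
\[
[F]_{D,\mathcal B}:=\inf_\Pi\ \sup_{a\in\A}\|F_a-\Pi(a)\|_{\mathcal B},
\]
where $\Pi$ ranges over the polynomials in $a$ of degree at most $D$ with coefficients in $\mathcal B$. No bound on the coefficients is required.

This quantity is computed by a linear operation. Take a basis of the scalar polynomials of degree at most $D$, restricted to $\A$. Choose nodes $a_j\in\A$ at which the modulus of its Vandermonde determinant is at least half of its supremum. By Cramer's rule, the Lagrange polynomials $l_j$ satisfy $|l_j|\le2$ on $\A$. Hence
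\begin{equation}\label{eq.lag}
[F]_{D,\mathcal B}\le\sup_{a\in\A}\Big\|F_a-\sum_jl_j(a)F_{a_j}\Big\|_{\mathcal B}\le C(n,D)\,[F]_{D,\mathcal B}.
\end{equation}

Let $\lambda>0$ be small. We set $I=[-6\lambda^2,-5\lambda^4]$, and
\[
S=\{x\in B_{1/2}:|y|\ge\lambda^{n+6}\}\times[-6\lambda^2,-5\lambda^2],\qquad S'=\{\lambda X:X\in S\}.
\]

\begin{defi}
An exact solution $U$ in $\C_2$ is \emph{$\lambda$-regular} if $|U|\le\lambda^{-1}$, and every thin point of $\overline{B_1}\times I$ is $\frac32\eta_\circ$-stable for $U$, at a scale in $[\lambda^5,\frac12]$ and with amplitude at least $\lambda^{10}$.
\end{defi}

\begin{prop}\label{prop.poly}
There is $N_0$, depending only on $n$, with the following property. Given $M,D\in\N$, there are $D'\in\N$ and $\lambda_\circ>0$, depending only on $n$, $M$ and $D$, such that for $\lambda<\lambda_\circ$ the following holds.

Let $U$ be $\lambda$-regular, and let $\{V_a\}_{a\in\A}$ be exact solutions with $|V_a-U|\le\lambda^{N_0}$ in $\C_2$. Then
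\[
[V]_{D',L^2(S')}\le\lambda^{-N_0}[V]_{D,L^2(S)}+\lambda^M .
\]
\end{prop}

It is essential that $N_0$ does not depend on $M$.

\begin{proof}
In this proof, $c$ denotes positive exponents that depend only on $n$. Constants $C$ may also depend on $M$ and $D$. Set $\omega=\lambda^{N_0/4}$.

\smallskip\noindent{\bf Step 1: fixing the contact set.}
If $N_0>10$, Proposition~\ref{prop.reg} applies to $U$ and to each $V_a$ around every thin point of $\overline{B_1}\times I$. At points of $\Gamma(U)$, the model must be the $\frac32$-homogeneous one.

It follows that, in $B_{3/4}\times I$, the slices $\Gamma_t$ of $\Gamma(U)$ are smooth hypersurfaces of $\R^n$. The nearest point projection $\pi(\cdot,t)$ onto $\Gamma_t$ is smooth within distance $\lambda^6$ of $\Gamma_t$. Let $\nu$ be the tangential unit normal to $\Gamma_t$ that points to $\{U>0\}$.

By the lower bound in Proposition~\ref{prop.reg}, the local graphs of $U$ and $V_a$ differ by at most $C\lambda^{2(N_0-10)/3}$. So $\Lambda(V_a)$ is obtained from $\Lambda(U)$ by moving each point of $\Gamma_t$ by $h_a\nu$, for a smooth function $h_a$ on $\Gamma(U)$ with $|h_a|\le C\lambda^{-c}\omega^2$. Let $\chi$ be a smooth function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and define
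\[
\xi_a(x,t)=\chi\big(\lambda^{-n-7}{\rm dist}(x,\Gamma_t)\big)\,(h_a\nu)(\pi(x,t),t).
\]
By Proposition~\ref{prop.reg} and the implicit function theorem, and then by interpolation,
\begin{equation}\label{eq.xi}
\|\xi_a\|_{C^k}\le C_k\lambda^{-ck}\ \textrm{ for all }k\ge1,\qquad\|\xi_a\|_{C^2}\le C\lambda^{-c}\omega .
\end{equation}
Here the norms are taken in the variables $(x,t)\in B_{2/3}\times I$. The field $\xi_a$ is tangential, and vanishes on $S\cup S'$. If $N_0$ is large, $x\mapsto x+\xi_a(x,t)$ is a diffeomorphism that takes $\Lambda(U)$ onto $\Lambda(V_a)$. Thus the functions
\[
w_a:=V_a(x+\xi_a,t)-U,\qquad Y_a:=w_a-\xi_a\cdot\nabla U
\]
are continuous, vanish on $\Lambda(U)$, and are smooth elsewhere. Both are equal to $V_a-U$ on $S\cup S'$. (The function $Y_a$ is the ``good unknown'' of \cite{Ali89}.)

Let $G=({\rm Id}+D\xi)^{-1}$, and define
\[
L_\xi v:={\rm div}\big((GG^T-{\rm Id})\nabla v\big)+\big(G\,\de_t\xi-GG^T\nabla\log\det G\big)\cdot\nabla v .
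\]
By the chain rule, $Hw_a=L_{\xi_a}(U+w_a)$ outside $\Lambda(U)$. The part of $L_\xi U$ that is linear in $\xi$ is
\[
(\de_t\xi-\Delta\xi)\cdot\nabla U-2D\xi:D^2U=H(\xi\cdot\nabla U).
\]
Therefore, outside $\Lambda(U)$,
\begin{equation}\label{eq.Y}
HY_a=g^0_a+{\rm div}\,g^1_a,\qquad g_a=(g_a^0,g_a^1)=\mathcal F_1(j\xi_a)\nabla w_a+\mathcal F_2(j\xi_a)\nabla U .
\end{equation}
Here $j\xi=(D\xi,D^2\xi,\de_t\xi)$. The matrices $\mathcal F_1,\mathcal F_2$ are fixed smooth functions near $0$, which vanish there to first and second order, respectively.

\smallskip\noindent{\bf Step 2: a linear estimate.}
For $0\le i\le2M+5$, let $\D_i=B_{r_i}\times[t_i,-5\lambda^4]$. The $r_i$ are equally spaced and decrease from $\frac12$ to $\frac14$. The $t_i$ are equally spaced and increase from $-6\lambda^2$ to $-5\lambda^2$. Set $\|Y\|_{E_i}=\|Y\|_{L^2(\D_i)}+\|\nabla Y\|_{L^2(\D_i)}$.

Let $Y$ be continuous, with $|Y|\le C\lambda^{-c}$ and $Y=0$ on $\Lambda(U)$. Assume that, outside $\Lambda(U)$, it is smooth and solves $HY=g^0+{\rm div}\,g^1$. We claim that
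\begin{equation}\label{eq.en}
\|Y\|_{E_{i+1}}\le C\lambda^{-c}\big(\|g\|_{L^2(\D_i)}+\|Y\|_{L^2(S)}\big)+O(\lambda^\infty).
\end{equation}
Let $\zeta$ be a cutoff supported in $B_{r_i}$ and equal to $1$ in $B_{(r_i+r_{i+1})/2}$. Set $\psi=\zeta\exp(-(|x|-r_{i+1})_+/\lambda)$, so that $|\nabla\psi|\le\psi/\lambda+O(\lambda^\infty)$. Testing the equation with $Y\psi^2$ gives
\[
\frac{d}{dt}\int(Y\psi)^2+\int|\nabla(Y\psi)|^2\le\frac{C}{\lambda^{2}}\int(Y\psi)^2+C\int_{B_{r_i}}|g|^2+O(\lambda^\infty).
\]
(To justify this, use $(Y-\sigma)_+-(Y+\sigma)_-$, which is supported away from $\Lambda(U)$, and let $\sigma\downarrow0$.) Moreover, with $d=\lambda^{n+6}$, Poincar\'e's inequality in the variable $y$ gives
\[
\int(Y\psi)^2\le Cd^2\int|\nabla(Y\psi)|^2+C\int_{\{|y|\ge d\}}(Y\psi)^2 .
\]
On $[t_i,t_{i+1}]$, the last term is controlled by the values of $Y$ on $S$. So on this interval $\int(Y\psi)^2$ is damped at a rate comparable to $d^{-2}$, and its value at time $t_i$ contributes $O(\lambda^\infty)$ at time $t_{i+1}$. Its value at $t_{i+1}$ is thus bounded by the square of the right-hand side of \eqref{eq.en}. Gronwall's inequality on the remaining interval, of length at most $6\lambda^2$, proves the claim.

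Applying \eqref{eq.en} to $w_a$, and using \eqref{eq.xi} and the Lipschitz estimate for $V_a$, we get
\begin{equation}\label{eq.small}
\|w_a\|_{E_1}\le C\lambda^{-c}\omega .
\end{equation}

\smallskip\noindent{\bf Step 3: recovering the free boundary.}
Let $\bar Y=\sum_jc_jY_{a_j}$ be a finite linear combination with $\sum_j|c_j|\le C$. Let $\bar h$, $\bar\xi$, $\bar w$ be the same combination of the $h_a$, $\xi_a$, $w_a$. We claim that
\begin{equation}\label{eq.rec}
\|\bar\xi\|_{C^2(\D_{i+1})}+\|\bar w\|_{E_{i+1}}\le C\lambda^{-c}\|\bar Y\|_{E_i}+\lambda^{M+2}.
\end{equation}
For $(x,t)\in\Gamma(U)$ and $0<s<\frac12\lambda^{n+7}$, we have
\[
Y_a(x+s\nu,t)=V_a(x+h_a\nu+s\nu,t)-U(x+s\nu,t)-h_a\,\de_\nu U(x+s\nu,t).
\]
By \eqref{eq.exp}, the first two terms have expansions that start with $s^{3/2}$. The expansion of the third starts with $s^{1/2}$. Hence, for every $k\ge 1$,
\[
\bar Y(x+s\nu,t)=s^{1/2}\Big(-b_0\,\bar h(x,t)+\sum_{0<j<k}\bar b_js^j+O\big(C_k\lambda^{-ck}s^k\big)\Big),
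\]
where $b_0\ge\lambda^{c}$ depends only on $U$ and on the point. All norms on polynomials of degree less than $k$ are equivalent. So, for $s_\circ\le\frac12\lambda^{n+7}$,
\[
|\bar h(x,t)|\le C_k\lambda^{-c}s_\circ^{-1}\Big(\int_0^{s_\circ}\bar Y(x+s\nu,t)^2\,ds\Big)^{1/2}+C_k\lambda^{-ck}s_\circ^k .
\]
We take $s_\circ$ to be a power of $\lambda$, depending only on $n$, for which the last term is at most $C_k\lambda^k$. We then integrate the square over $\Gamma(U)$, and use the trace inequality on $\{y=0\}$. This gives
\[
\|\bar\xi\|_{L^2}\le C_k\lambda^{-c}\big(\|\bar Y\|_{E_i}+\lambda^k\big)
\]
in a cylinder halfway between $\D_i$ and $\D_{i+1}$. On Euclidean cubes of side $\sigma<1$ in $\R^{n+2}$,
\[
\|\bar\xi\|_{C^2}\le C_k\big(\sigma^{-2-\frac{n+2}{2}}\|\bar\xi\|_{L^2}+\sigma^{k-2}\|\bar\xi\|_{C^k}\big).
\]
By \eqref{eq.xi}, we can take $\sigma$ to be a power of $\lambda$, depending only on $n$, for which the last term is at most $C_k\lambda^{k-c}$. Choosing $k$ large, we obtain the bound for $\bar\xi$. The bound for $\bar w=\bar Y+\bar\xi\cdot\nabla U$ follows, since $\nabla_{x'}U$ and $\nabla\nabla_{x'}U$ are bounded by $C\lambda^{-c}$ in $L^2$.

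\smallskip\noindent{\bf Step 4: iteration.}
For odd $i$, and degrees $D=D_1\le D_3\le\dots$ to be chosen, let
\[
\delta_i:=[\xi]_{D_i,C^2(\D_i)}+[w]_{D_i,E_i}.
\]
In the formula for $g_a$ in \eqref{eq.Y}, replace $\xi_a$ and $w_a$ by polynomials in $a$ of degree $D_i$ that approximate them within $C\delta_i$. By \eqref{eq.xi} and \eqref{eq.small}, these polynomials have size at most $C\lambda^{-c}\omega\le\lambda$ on $\A$. Replace also $\mathcal F_1,\mathcal F_2$ by their Taylor polynomials of high degree.

The result is a polynomial in $a$, whose degree $D_{i+2}$ depends only on $n$, $M$ and $D_i$. Since $g_a$ is at least quadratic in $(\xi_a,w_a)$,
\[
[g]_{D_{i+2},L^2(\D_i)}\le C\lambda^{-c}\omega\,\delta_i+\lambda^{M'},
\]
where $M'$ is as large as we wish, by the choice of the Taylor polynomials.

We now apply \eqref{eq.en} and \eqref{eq.rec} to the combinations $\bar Y=Y_a-\sum_jl_j(a)Y_{a_j}$ from \eqref{eq.lag}, for the degree $D_{i+2}$. We obtain
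\[
\delta_{i+2}\le C\lambda^{-c}\big(\omega\,\delta_i+[V]_{D,L^2(S)}\big)+C\lambda^{M+2}.
\]
Fix $N_0$, depending only on $n$, so that $\lambda^{-c}\omega\le\lambda^2$ for all the exponents $c$ above. Then $\delta_1\le1$, and the coefficient of $\delta_i$ is at most $\lambda$ when $\lambda$ is small. After $M+1$ iterations,
\[
\delta_{2M+3}\le\lambda^{-N_0}[V]_{D,L^2(S)}+\lambda^M .
\]
Since $S'\subset\D_{2M+3}$, and $w_a=V_a-U$ on $S'$, the proof is complete.
\end{proof}

\section{Proof of the main result}\label{sec.main}

We use the following fact from real algebraic geometry.

\begin{lem}[{\cite[Chapter 4]{YC04}}]\label{lem.semi}
Let $\A$ be a subset of the closed unit ball of $\R^{n+1}$, defined by $J$ non-strict polynomial inequalities of degree at most $D$. Then $\A$ has at most $C$ connected components. Any two points of the same component are joined by a curve in $\A$ of length at most $C$. The constant $C$ depends only on $n$, $J$ and $D$.
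\end{lem}

We identify thin points with parameters $a=(x',t)\in\R^{n+1}$, and denote by $\mathbb B_\delta(P)$ the closed Euclidean ball in this space. Let $P$ be a degenerate point of homogeneity $\kappa\in\{2,3\}$. If $\kappa=3$, let $\alpha$ be as in Proposition~\ref{prop.deg}; if $\kappa=2$, let $\alpha=1$. We set
\[
N_1=N_0+n+8,\qquad \beta_0=\frac{N_1+20}{\alpha},\qquad \beta=3\beta_0+N_1+2n+13,
\]
and
\[
\rho_j=\lambda^{\beta_0+j},\qquad\delta=\lambda^{\beta}.
\]
For $J\in\N$, consider the points at which $u$ remains close to $u(P+\cdot)$ down to the scale $\rho_J$:
\[
G_{\lambda,J}(P):=\big\{a\in\mathbb B_\delta(P):\ \|u(a+\cdot)-u(P+\cdot)\|_{\rho_j}\le\lambda^{N_1}\rho_j^\kappa\ \textrm{ for }0\le j\le J\big\}.
\]
Notice that $\beta$ does not depend on $J$.

\begin{prop}\label{prop.cover}
Let $J\in\N$. For all small $\lambda$, the time coordinates of the points of $G_{\lambda,J}(P)$ are covered by $C$ intervals of length $\lambda^J$, where $C$ depends only on $n$ and $J$.
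\end{prop}

\begin{proof}
Assume $P=0$. Let $\tilde u$ be the exact solution in $\C_{4\rho_0}$ that equals $u$ on the parabolic boundary. By \eqref{eq.kato}, $|\tilde u-u|=O(\lambda^\infty)$. For $0\le j\le J$ and $a\in\mathbb B_\delta$, set
\[
U_j=\rho_j^{-\kappa}\tilde u(\rho_j\cdot),\qquad V_{a,j}=\rho_j^{-\kappa}\tilde u(a+\rho_j\cdot).
\]
These are exact solutions in $\C_3$, and $|U_j|\le C$ there by \eqref{eq.two}.

\smallskip\noindent{\bf Step 1.} We check that each $U_j$ is $\lambda$-regular. Let $X\in\overline{B_1}\times I$ be thin.

If $\kappa=2$, write $\rho_jX=(x',0,-r^2)$. Then $r\ge\lambda^2\rho_j$. Since $\rho_j\le\lambda^{18}$, we have $|x'|\le\rho_j\le r^{9/10}$. Apply Proposition~\ref{prop.horn} with $\eps=1/(\beta_0+J+2)$, so that $r^\eps\ge\lambda$. After rescaling, the scale lies in $[\lambda^3,\frac12]$ and the amplitude is at least $\lambda^7$.

If $\kappa=3$, then $U_j=q_P+O(\lambda^{20})$ in $Q_2$. At $X=(x',0,t)$ we have $k:=Bx'\cdot x'-k_\circ t\ge5k_\circ\lambda^4$, and
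\[
U_j(X+\lambda^5\,\cdot)=-k\lambda^5|y|+O(\lambda^{10})\quad\textrm{in}\quad\C_1 .
\]
So $X$ is $O(\lambda)$-stable at scale $\lambda^5$, with amplitude $k\lambda^5\ge\lambda^{10}$.

\smallskip\noindent{\bf Step 2.} Let $M_j=N_1+(J-j)(N_0+n+10)$. We construct sets
\[
\mathbb B_\delta=\A_0\supset\A_1\supset\dots\supset\A_J\supset G_{\lambda,J}(0),
\]
and degrees $D_j$ depending only on $n$ and $J$, such that for parameters $a\in\A_j$
\begin{equation}\label{eq.ind}
|V_{a,j}-U_j|\le\lambda^{N_0}\ \textrm{ in }\C_2,\qquad[V_{\cdot,j}]_{D_j,L^2(S)}\le\lambda^{M_j}.
\end{equation}

For $j=0$, the first bound holds because $u$ is Lipschitz and $\delta\rho_0^{-3}\le\lambda^{N_0+1}$. For the second, notice that $V_{a,0}$ is the translate of $U_0$ by $(x'/\rho_0,0,t/\rho_0^2)$, where $a=(x',t)$. The function $U_0$ is caloric in $\{y\neq0\}$, so its derivatives of order $k$ near $S$ are bounded by $C_k\lambda^{-2(n+6)k}$. Hence Taylor's formula in $a$ has remainder at most
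\[
C_k\big(\delta\rho_0^{-2}\lambda^{-2(n+6)}\big)^k\le C_k\lambda^k ,
\]
and we take $k=M_0+1$.

Assume \eqref{eq.ind} for some $j<J$. Let $\Pi_j$ be a polynomial of degree $D_j$ that approximates $V_{a,j}$ in $L^2(S)$ within $2\lambda^{M_j}$, for $a\in\A_j$. Define
\[
\A_{j+1}:=\big\{a\in\A_j:\ \|\Pi_j(a)-U_j\|^2_{L^2(S)}\le\lambda^{2(N_1-1)}\big\}.
\]
This adds one polynomial inequality, of degree at most $2D_j$. Since $M_j\ge N_1$, the set $\A_{j+1}$ contains $G_{\lambda,J}(0)$.

For $a\in\A_{j+1}$, we have $\|V_{a,j}-U_j\|_{L^2(S)}\le2\lambda^{N_1-1}$. We apply \eqref{eq.fwd} with $r=\lambda$ and $R=\frac12$, and use \eqref{eq.ind} in the strip $\{|y|<\lambda^{n+6}\}$. This gives
\[
\sup_{\C_{2\lambda}}|V_{a,j}-U_j|\le C\lambda^{-n-3}\big(\lambda^{N_1-1}+\lambda^{n+8}\lambda^{N_0}\big)+O(\lambda^\infty)\le\lambda^{N_0+3}.
\]
Since $V_{a,j+1}=\lambda^{-\kappa}V_{a,j}(\lambda\,\cdot)$ and $\kappa\le3$, this is the first bound in \eqref{eq.ind} for $j+1$. The second follows from Proposition~\ref{prop.poly}:
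\[
[V_{\cdot,j+1}]_{D_{j+1},L^2(S)}=\lambda^{-\kappa-\frac{n+3}2}[V_{\cdot,j}]_{D_{j+1},L^2(S')}\le2\lambda^{M_j-N_0-3-\frac{n+3}{2}}\le\lambda^{M_{j+1}} .
\]

\smallskip\noindent{\bf Step 3.} Let $\rho=\rho_J$. We claim that there are no two points $a_1=(x_1',t_1)$ and $a_2=(x_2',t_2)$ in $\A_J$ with
\[
|x_1'-x_2'|\le\lambda\rho,\qquad t_1-t_2=\rho^2/4 .
\]
Otherwise, $V_{a_2,J}(x,0)=V_{a_1,J}(x+z,-\frac14)$ for some tangential $z$ with $|z|\le\lambda$. Take $x=e_{n+1}$. By \eqref{eq.ind} and the Lipschitz bound for $U_J$,
\[
U_J(e_{n+1},0)-U_J(e_{n+1},-\tfrac14)\le C\lambda .
\]
On the other hand, the left-hand side equals
\[
\rho^{2-\kappa}\int_{-1/4}^0\theta(\rho e_{n+1},\rho^2t)\,dt+O(\lambda^\infty).
\]
If $\kappa=3$, this is bounded below by a positive constant, since $\theta\ge c|y|$. If $\kappa=2$, it is at least $c_\eps\rho^\eps$ for every $\eps>0$, by Lemma~\ref{lem.theta}. In both cases it exceeds $\lambda^{1/2}$ for small $\lambda$. This contradiction proves the claim.

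By continuity, $t$ varies by at most $\rho^2/4$ along any curve in $\A_J$ of length at most $\lambda\rho$. By Lemma~\ref{lem.semi}, the set $\A_J$ has at most $C$ components. On each of them, the oscillation of $t$ is at most $C(\lambda\rho)^{-1}\rho^2\le\lambda^J$.
\end{proof}

It remains to show that nearby degenerate points belong to $G_{\lambda,J}(P)$, after a countable decomposition.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Packing dimension is countably stable, and it is an upper bound for Hausdorff dimension. So it is enough to treat the following two kinds of sets $\Sigma$, inside a fixed compact subset of the open cylinder: the quadratic points, and the cubic points at which Proposition~\ref{prop.deg} holds with a given $\alpha\in\{1,\frac12,\frac13,\dots\}$. This fixes $\beta_0$ and $\beta$.

Let $J\in\N$. We claim that $\Sigma$ is a countable union of sets $\Sigma_i$ such that
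\begin{equation}\label{eq.sep}
\Sigma_i\cap\mathbb B_\delta(P)\subset G_{\lambda,J}(P)\quad\textrm{for all }P\in\Sigma_i\textrm{ and all small }\lambda .
\end{equation}
For $a\in\Sigma_i\cap\mathbb B_\delta(P)$, let $w=u(a+\cdot)-u(P+\cdot)$. Then $|w|\le C\delta$, since $u$ is Lipschitz.

In the quadratic case, let $\eps=1/(\beta_0+J)$. Choose $\eta$ so small that $\eta$-quadratic scales satisfy the geometric hypothesis of Lemma~\ref{lem.three} for $\mu=2-\eps$. Let $\Sigma_i$ be the set of points of $\Sigma$ where $u$ is $\eta$-quadratic at all scales $\rho\le1/i$. Then Lemma~\ref{lem.three} applies to $w$, with $R=1/i$ and $|g|\le C\delta$. Since $\|w\|_\ell=O(\ell^2)$, letting $\ell\to0$ gives
\[
\|w\|_\rho\le C_i\,\delta\rho^{2-\eps}\le C_i\,\delta\lambda^{-1}\rho^2\le\lambda^{N_1}\rho^2\quad\textrm{for}\quad\rho_J\le\rho\le\rho_0 .
\]

In the cubic case, let $\Sigma_i$ be the set of $P\in\Sigma$ such that $|u(P+X)-q_P(X)|\le i|X|^{3+\alpha}$ in $Q_{1/i}$. Comparing the two expansions at the scale $\rho_0$, we get $\|q_a-q_P\|_1\le C_i(\rho_0^\alpha+\delta\rho_0^{-3})$. Hence
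\[
\|w\|_\rho\le C_i(\rho_0^\alpha+\delta\rho_0^{-3})\rho^3\le\lambda^{N_1}\rho^3\quad\textrm{for}\quad\rho\le\rho_0 .
\]
This proves \eqref{eq.sep}.

Let $\Sigma_{i,k}$ be the set of $P\in\Sigma_i$ for which \eqref{eq.sep} and Proposition~\ref{prop.cover} hold for all $\lambda<1/k$. These sets cover $\Sigma$. Each of them is covered by $C\delta^{-n-1}$ balls $\mathbb B_\delta(P)$ with $P\in\Sigma_{i,k}$. So its projection on the time axis is covered by $C\lambda^{-(n+1)\beta}$ intervals of length $\lambda^J$, for all $\lambda<1/k$. This projection has therefore upper Minkowski dimension at most $(n+1)\beta/J$.

Since $J$ is arbitrary and $\beta$ does not depend on $J$, the projection of $\Sigma$ has packing dimension zero. The last sentence of the theorem follows from the regularity of the free boundary near regular points \cite{DGPT17,BSZ17}.
\end{proof}

\section{Examples with many singular times}\label{sec.ex}

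We construct a front that moves with infinite speed at each of the prescribed times. The region that has already left the contact set influences the front. We cancel the smooth part of this influence by a fixed point argument, and control the rest by a barrier.

\begin{proof}[Proof of Theorem~\ref{thm.ex}]
We may assume $n=1$, since a solution extends trivially to more variables. We write $(x,y)\in\R^2$, and shift time by $\frac12$. Let $\delta>0$ be a small absolute constant.

\smallskip\noindent{\bf Step 1.} We first realize $\mathcal T$ as a set of critical values, by a classical construction (see \cite{BN96}). Let $g_1\ge g_2\ge\dots$ be the lengths of the bounded components of $\R\setminus\mathcal T$. Since $\mathcal T$ has Minkowski dimension zero, it is a null set, and $g_k=O(k^{-N})$ for every $N$.

Place disjoint open intervals of lengths $k^{-2}/4$ in $[0,\frac12]$, in the same order as these components. Let $\tau_0$ be $\min\mathcal T$ plus a sum of rescaled copies of a fixed smooth step function, the $k$-th of which increases by $g_k$ across the $k$-th interval. The series converges in every $C^j$. Each $T\in\mathcal T$ is equal to $\tau_0(x_T)$, for some $x_T\in[0,\frac12]$ at which all derivatives of $\tau_0$ vanish.

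Modify $\tau_0$ away from $[0,\frac12]$ to make it $2$-periodic, and set $\tau=\eps\tau_0$. If $\eps$ is small, then for all $x\in\R$ and $T\in\mathcal T$,
\begin{equation}\label{eq.tau}
|\tau(x)|\le\delta/2,\qquad|\tau(x)-\tau(x_T)|\le\tfrac\delta2|x-x_T|^3 .
\end{equation}

\smallskip\noindent{\bf Step 2.} Let $\sigma=\sigma(x)$ be smooth and $2$-periodic, with $|\sigma|\le\delta$. Let $v_\sigma$ be the periodic solution, bounded on bounded time intervals, of
\[
Hv=0\ \textrm{ in }\{y>0\},\qquad\min\{v,\,-\de_yv-t+\sigma\}=0\ \textrm{ on }\{y=0\},
\]
with $v=0$ for $t\le-\delta$. The comparison principle gives $\de_tv_\sigma\ge0$ and, for $t\le\delta$,
\begin{equation}\label{eq.v}
0\le v_\sigma\le C\delta^{3/2},\qquad|v_{\sigma_1}-v_{\sigma_2}|\le C\delta^{1/2}\sup|\sigma_1-\sigma_2| .
\end{equation}
Let $\psi$ be harmonic in $\{y>0\}$ and smooth up to the boundary, with $\de_y\psi=\sigma$ on $\{y=0\}$. Then
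\[
u:=v_\sigma+ty+\tfrac16y^3-\psi
\]
solves the parabolic Signorini problem with the smooth obstacle $\varphi=-\psi(\cdot,0)$, and $\de_tu\ge y$. On $\{y=0\}$, the function $u-\varphi$ is the trace $w$ of $v_\sigma$.

Let $G(h,s)=(4\pi s)^{-1/2}e^{-h^2/4s}$. By the Poisson formula for the heat equation in a half-plane,
\[
-\de_yv_\sigma(x,0,t)=\int_0^\infty\Big(w(x,t)-\int_\R G(h,s)\,w(x-h,t-s)\,dh\Big)\frac{ds}{2\sqrt\pi s^{3/2}} .
\]
The integral converges at $s=0$ because $w\in H^{3/2,3/4}$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
R_\sigma(x,t):=\int_0^\infty\!\!\int_\R\chi\Big(\frac s{|h|^3}\Big)G(h,s)\,w(x-h,t-s)\,dh\,\frac{ds}{2\sqrt\pi s^{3/2}} .
\]
On the support of this kernel we have $h^2/s\ge cs^{-1/3}$. So the kernel, extended by zero to $s\le0$, is $C^\infty$ in $\R^2$, and decays rapidly in $h$ for bounded $s$. Hence, for $t\le\delta$, every $C^k$ norm of $R_\sigma$ is at most $C_k\sup_{t\le\delta}|w|$.

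By \eqref{eq.v}, the map $\sigma\mapsto\tau+R_\sigma(\cdot,\tau(\cdot))$ preserves the bound $|\sigma|\le\delta$, and is a contraction in the uniform norm. Its range is bounded in every $C^k$. Therefore it has a $C^\infty$ fixed point, which is our choice of $\sigma$.

Let $G^\flat(h,s)=(1-\chi(s/|h|^3))\,G(h,s)$. This function is even in $h$, is supported in $\{|h|^3\le s\}$, and has integral at most $1$ in $h$. Let
\[
\mathcal LF(x,t):=\int_0^\infty\Big(F(x,t)-\int_\R G^\flat(h,s)\,F(x-h,t-s)\,dh\Big)\frac{ds}{2\sqrt\pi s^{3/2}} .
\]
Then $\mathcal Lw=-\de_yv_\sigma+R_\sigma$. So, for $|t|\le\delta$,
\begin{equation}\label{eq.L}
\mathcal Lw\ge t-\tau(x)+R_\sigma(x,t)-R_\sigma(x,\tau(x))=\gamma(x,t)\,(t-\tau(x)),
\end{equation}
with equality where $w>0$. Here $\frac12\le\gamma\le2$, because $|\de_tR_\sigma|\le C\delta^{3/2}$.

\smallskip\noindent{\bf Step 3.} Fix $T\in\mathcal T$, and set
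\[
z=x-x_T,\qquad b=\delta|z|^3,\qquad\zeta=t-\tau(x_T)+b,\qquad F=2\zeta_+^{3/2}.
\]
We claim that $w\le F$ for $t\le\delta$. To prove it, we estimate $\mathcal LF$ for $|z|\le1$ and $|t|\le\delta$.

Let $\xi=\delta(|z-h|^3-|z|^3)$, so that $F(x-h,t-s)=2(\zeta-s+\xi)_+^{3/2}$. We have
\[
|\xi|\le C\delta(z^2|h|+|h|^3),\qquad\big|\xi+3\delta z|z|h\big|\le C\delta(h^2+|h|^3).
\]
On the support of $G^\flat$, the first bound gives $|\xi|\le Cb+s/2$. So only the values $s\le s_\circ:=2\zeta_++2Cb\le1$ contribute to the inner integral. For these we use
\[
(\zeta-s+\xi)_+^{3/2}\le(\zeta-s)_+^{3/2}+\tfrac32(\zeta-s)_+^{1/2}\xi+|\xi|^{3/2}.
\]
Since $G^\flat$ is even in $h$, we get
\[
\int_\R G^\flat\,(\zeta-s+\xi)_+^{3/2}\,dh\le(\zeta-s)_+^{3/2}+C\delta\zeta_+^{1/2}s+C\delta^{3/2}\big(|z|^3s^{3/4}+s^{9/4}\big).
\]
The integral of the error terms against $s^{-3/2}$ over $(0,s_\circ)$ is at most $C\delta^{1/2}(\zeta_++b)$. The main term gives the half-derivative of $\zeta_+^{3/2}$, which is $\frac{3\sqrt\pi}{4}\zeta_+$. As $\frac{3\sqrt\pi}{4}>1$, for small $\delta$ we find
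\[
\mathcal LF\ge2\zeta_+-\tfrac14b\ge\gamma\,(\zeta-\tfrac12b)\ge\gamma\,(t-\tau(x)),
\]
where the last inequality follows from \eqref{eq.tau}.

Suppose that $w-F$ is positive somewhere in $\{t\le\delta\}$. Since $w$ is $2$-periodic and $F$ increases with $|z|$, the maximum is attained at a point with $|z|\le1$ and $|t|\le\delta$. At that point $w>0$, so \eqref{eq.L} gives $\mathcal Lw\le\mathcal LF$. But $\mathcal L(w-F)>0$ at a positive maximum. This proves the claim.

\smallskip\noindent{\bf Step 4.} By Step 3,
\begin{equation}\label{eq.van}
w=0\quad\textrm{in}\quad\{t\le\tau(x_T)-\delta|x-x_T|^3\}.
\end{equation}
For $\tau(x_T)<t\le\delta$, we have $\mathcal Lw(x_T,t)>0$ by \eqref{eq.L}, and hence $w(x_T,t)>0$. So $(x_T,0,\tau(x_T))$ is a free boundary point. By \eqref{eq.van}, every blow-up at this point vanishes on $\{y=0,\ t<0\}$, so the point is not regular. Since $\tau(x_T)=\eps T$, the theorem follows.
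\end{proof}

\end{document}
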